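# Partial regularity of the free boundary in the nonlinear one-phase Stefan problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study viscosity solutions of the one-phase Stefan problem with a fully nonlinear operator and a nonlinear free boundary law. Without any flatness or nondegeneracy hypothesis, we prove that the moving free boundary is a $C^{1,\gamma}$ hypersurface in space and time outside a closed set whose spatial projection has dimension at most $n-\varepsilon_*$. The constant $\varepsilon_*>0$ depends only on the dimension and the ellipticity. The operator need not be convex, homogeneous or differentiable.

**Keywords:** Stefan problem, fully nonlinear parabolic equations, free boundary, partial regularity.

## 1. Introduction

Let $D\subset\mathbb R^n$, $n\ge2$, be open and let $u(x,t)\ge0$ be the temperature of a melting medium. We write
$$\Omega_t=\{u(\cdot,t)>0\},\qquad K_t=D\setminus\Omega_t,\qquad W_t=D\cap\overline{\Omega_t},\qquad \Gamma=\partial\{u>0\}$$
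for the water, the ice, the closure of the water and the free boundary. The classical one-phase Stefan problem is
$$u_t=\Delta u\ \text{ in }\{u>0\},\qquad u_t=|\nabla u|^2\ \text{ on }\Gamma. \tag{1}$$

For (1) there is a regularity theory for arbitrary solutions, because $\int u\,dt$ solves an obstacle problem [10]. Caffarelli [5] proved that the free boundary is regular wherever the ice has positive density. Figalli, Ros-Oton and Serra [13] showed that the singular set has parabolic dimension at most $n-1$.

This paper concerns the *nonlinear Stefan problem*
$$u_t=F(D^2u)\ \text{ in }\{u>0\},\qquad u_t=|\nabla u|\,g(\nabla u)\ \text{ on }\Gamma, \tag{2}$$
in which the front moves with normal velocity $g(\nabla u)$. Let $\mathcal P^\pm$ be the Pucci operators with constants $\Lambda^{-1},\Lambda$. We assume $F(0)=0$, $g(0)=0$ and
$$\begin{gathered}\mathcal P^-(M-N)\le F(M)-F(N)\le\mathcal P^+(M-N),\\ |g(p)-g(q)|\le\Lambda|p-q|,\qquad g(sp)-g(s'p)\ge\Lambda^{-1}(s-s')|p|\quad(s\ge s'\ge0).\end{gathered}\tag{3}$$
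A constant is *universal* if it depends only on $n$ and $\Lambda$.

Integration in time does not turn (2) into an obstacle problem, and the known regularity theorems are conditional. Athanasopoulos, Caffarelli and Salsa [3, 4] treated Lipschitz and flat free boundaries of two-phase problems, and Milakis [17] considered concave homogeneous operators. De Silva, Forcillo and Savin [9] proved a flatness theorem for (1) by linearization. Their method was carried over to equations with sources in [11], and to (2) by Y. Wang [19], whose paper is our starting point; see also [12]. Compared with [19], we allow $g$ to be anisotropic, and we require it to be Lipschitz with $g(0)=0$.

These works start from a free boundary that is already flat or Lipschitz. To our knowledge it was not known whether an arbitrary solution of (2) has any regular point at all. We prove that the free boundary is regular over almost every point of $D$.

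Call a point of $\Gamma$ *regular* if, in a neighborhood of it,

- $\{u>0\}=\{t>T(x)\}$, with $T\in C^{1,\gamma}$ and $\nabla T\neq0$;
- $\nabla u$ is Hölder continuous up to $\Gamma$, and $g(\nabla u)|\nabla T|=1$ on $\Gamma$.

Here $\gamma>0$ is a universal exponent. The remaining points of $\Gamma$ form the closed *singular set* $\Sigma$.

**Theorem 1.** *There is a universal $\varepsilon_*>0$ with the following property. Assume (3), and let $u$ be a viscosity solution of (2) in $D\times(-1,t_*)$ with $u(\cdot,0)\equiv0$. For $0<t<t_*$ put*
$$S_t=\{x\in D:\ (x,s)\in\Sigma\text{ for some }s\le t\}.$$
*Then $S_t$ is relatively closed. For every compact $D'\subset D$ and every $r\in(0,1)$, the set $S_t\cap D'$ can be covered by $C(u,t,D')\,r^{-n+\varepsilon_*}$ balls of radius $r$. In particular, the spatial projection of $\Sigma$ has Hausdorff dimension at most $n-\varepsilon_*$, and all the melting is done by the regular part of the front:*
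$$|\Omega_t|=\int_0^t\int_{\{x:\,(x,s)\in\Gamma\setminus\Sigma\}}g(\nabla u)\,d\mathcal H^{n-1}\,ds. \tag{4}$$

For a general solution, the theorem applies in the interior of the ice at any given time. It therefore covers all of the free boundary that has left its initial position.

Two colliding planar fronts give a singular set of dimension $n-1$, so $\varepsilon_*\le1$. We do not determine the best $\varepsilon_*$, and we make no claim about the behavior of the melting time $T$ at singular points. The bound has the same form as the partial regularity theorem of [2] for nonconvex elliptic equations.

Along the way we prove a flatness theorem that needs no lower bound on $u$. We say that a ball $B\subset D$ of radius $r$ is *$\epsilon$-flat at time $t_1$* if $B\subset\Omega_{t_1}$ and there is a unit vector $\nu$ such that
$$(X-Y)\cdot\nu\le\epsilon r\qquad\text{whenever } X\in K_t\cap B,\ Y\in W_t\cap B,\ t\le t_1 .$$
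This condition concerns only the order in which the points of $B$ melt.

**Theorem 2.** *There is a universal $\epsilon_0>0$ with the following property. Let $u$ be as in Theorem 1. If $B_r(x_1)$ is $\epsilon_0$-flat at time $t_1$, and $u\le\epsilon_0$ in $B_r(x_1)$ for $t\le t_1$, then every point of $\Gamma$ over $B_{r/2}(x_1)$ is regular.*

The proof of Theorem 1 has two parts. First, every small ball centered on the free boundary contains a flat ball of comparable size. The reason is that *roughness accelerates the front*. A front that is not flat at some scale has a pocket of water ahead of it, and on crossing the pocket it gains a fixed fraction of its speed. If this happened at many consecutive scales, the ice would melt faster than the available heat allows.

Second, flatness improves. As in [1, 7], we regard the front as the solution of a nonlocal equation of order one. We prove a Hölder estimate for its increments, as in the $C^{1,\alpha}$ theory of [6], by a maximum principle of Ishii–Lions type [15] involving four points. None of the flatness theorems cited above is used.

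Section 2 collects definitions and barriers. Section 3 finds the flat balls, Section 4 proves the improvement of flatness, and Section 5 completes the proofs.

## 2. Preliminaries

We write $x=(x',x_n)$, $Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^2,t_0]$ and $Q_r^+=Q_r\cap\{x_n>0\}$. Conditions (3) imply $\Lambda^{-1}|p|\le g(p)\le\Lambda|p|$. They are preserved by rotations and by the scaling $u\mapsto u(rx,r^2t)$.

**Definition 3.** A continuous $u\ge0$ is a *viscosity solution* of (2) if $u_t=F(D^2u)$ in $\{u>0\}$ in the viscosity sense and the following holds. Let $(x_0,t_0)\in\Gamma$, and let $\varphi$ be $C^2$ in $x$ and $C^1$ in $t$, with $\varphi=0$ and $\nabla\varphi\ne0$ at $(x_0,t_0)$. If $u\le\varphi^+$ (resp. $u\ge\varphi^+$) in some $Q_r(x_0,t_0)$, then $\varphi_t\le|\nabla\varphi|g(\nabla\varphi)$ (resp. $\ge$) at $(x_0,t_0)$.

This is the notion of [9]. A test function violating the inequality becomes a strict classical barrier if it is replaced by $(1\pm\eta)\varphi\mp C\varphi^2$.

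We call $v$ a *subsolution* if $v_t\le\mathcal P^+(D^2v)$, and a *supersolution* if $v_t\ge\mathcal P^-(D^2v)$. A solution $u$ of (2) is a subsolution across $\Gamma$. It has two further elementary properties.

*The water expands.* Comparison with $\eta e^{-\lambda t}(e^{-A|x-x_0|^2}-e^{-Ar^2})$, for large $A$ and $\lambda$, shows that $\Omega_t$ increases with $t$. Hence a solution that vanishes at one time vanishes at all earlier times. **From now on, all solutions are defined for $-\infty<t<t_*$ and vanish for sufficiently negative $t$.**

*The front does not jump.* If $(x_0,t_0)\in\Gamma$, then $u$ cannot vanish identically in any $Q_r(x_0,t_0)$, as the test function $(x-x_0)_1+2\Lambda(t-t_0)$ shows. Thus $W_t$ is the closure of $\bigcup_{s<t}\Omega_s$. The sets $\{(x,t):x\in K_t\}$ and $\{(x,t):x\in W_t\}$ are closed, and the slice of $\Gamma$ at time $t$ is $\Gamma_t=K_t\cap W_t$.

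We use the following standard results and their elliptic versions. See [6, 14, 18], together with [8] for solvability and [16, Theorem A.3] for Hopf's lemma in (d).

**Theorem 4.** *There is a universal $\gamma_0\in(0,1)$ such that the following hold.*

*(a) Nonnegative supersolutions satisfy the weak Harnack inequality and, at smooth boundaries, Hopf's lemma. If they are also subsolutions, they satisfy the Harnack inequality. Subsolutions satisfy $\sup_{Q_{1/2}}v\le C_q\|v^+\|_{L^q(Q_1)}$ for every $q>0$.*

*(b) Solutions of $v_t=F(D^2v)$ satisfy the comparison principle and interior $C^{1,\gamma_0}$ estimates. The difference of two solutions is both a subsolution and a supersolution. The Dirichlet problem in $Q_1^+$ with continuous data is solvable.*

*(c) If $v_t=F(D^2v)$ and $|v|\le1$ in $Q_1^+$, and $v=0$ on $\{x_n=0\}$, then $|v-\beta x_n|\le C\rho^{1+\gamma_0}$ in $Q_\rho^+$ for all $\rho\le\frac12$, with some $|\beta|\le C$.*

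*(d) Let $h$ be $C^{1,\gamma}$ in $x'$ and $C^{(1+\gamma)/2}$ in $t$. If $v$ is a positive solution in $\{x_n>h(x',t)\}$ that vanishes on the graph, then $\nabla v$ is Hölder continuous up to the graph and does not vanish there.*

**Lemma 5.** *Let $v_1\le v_2$ solve $v_t=F(D^2v)$ in $Q_r^+$ and be continuous on its closure. Suppose that $v_1\le H$, $v_2\ge-H$, and $v_1\le0\le v_2$ on $\{x_n=0\}$. Then, for some $|\beta|\le CH/r$ and all $\rho\le r/2$,*
$$v_1-CH(\rho/r)^{1+\gamma_0}\le\beta x_n\le v_2+CH(\rho/r)^{1+\gamma_0}\quad\text{in }Q_\rho^+ .$$

*Proof.* The solution with boundary values $\max\{v_1,\min\{0,v_2\}\}$ lies between $v_1$ and $v_2$. It is bounded by $H$ and vanishes on $\{x_n=0\}$. Apply Theorem 4(c). ∎

**Lemma 6.** *Let $\pi$ be $C^2$ in $x$ and piecewise $C^1$ in $t$ on $Q_\rho$, with $\frac12\le|\nabla\pi|\le2$ and $\rho(|D^2\pi|+|\pi_t|)\le\eta\le1$. Let $u$ solve (2).*

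*(i) If $v_t\le\mathcal P^+(D^2v)+M\rho^{-2}$ and $v\le M$ in $\{\pi>0\}$, and $v\le0$ on $\{\pi=0\}$, then $v\le CM\pi/\rho$ in $Q_{\rho/2}\cap\{\pi>0\}$.*

*(ii) If $u=0$ on $\{\pi\le0\}$ and $u\le a(\pi+\eta\rho)^+$, then $u\le a(1+C\eta)\pi^+$ in $Q_{\rho/2}$.*

*(iii) If $u>0$ on $\{\pi>0\}$ and $u\ge a(\pi-\eta\rho)$, then $u\ge a(1-C\eta)\pi^+$ in $Q_{\rho/2}$.*

*Proof.* Take $\rho=1$. For (i), fix $(x_1,t_1)\in Q_{1/2}$. In $Q_{1/2}(x_1,t_1)\cap\{0<\pi<1\}$ compare $v$ with
$$4M\big[C'(1-e^{-A\pi})+|x-x_1|^2+t_1-t\big],$$
where $A$ and then $C'$ are large. Evaluate at $(x_1,t_1)$. For (ii) and (iii), apply (i) to $\pm(u-a\pi)$ with $M=Ca\eta$. ∎

The next lemma converts bounds on the slope into bounds on the displacement of the front.

**Lemma 7.** *Let $\pi=\pi(x)$ be $C^2$ in $B=B_\rho(x_0)$, with $\pi(x_0)=0$ and $\nabla\pi(x_0)=\xi$. Suppose that $a>0$, $M\ge0$ and*
$$\big||\xi|-1\big|+\rho|D^2\pi|\le\eta\le c,\qquad (a+M)\rho\le c\eta^2,\qquad 0<\tau\le\rho^2/2,$$
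*where $c$ is small and universal.*

*(i) Suppose that $x_0\in W_0$, $\pi\ge0$ on $W_0\cap B$, and $u\le a(\pi+\eta\rho)^+$ in $Q_\rho(x_0,0)$. Then $\pi\le(g(a\xi)+Ca\eta)\tau$ at some point of $W_{-\tau}\cap B$.*

*(ii) Suppose that $x_0\in K_0$, $\pi\le M|t|$ on $K_t\cap B$ for $-\rho^2<t\le0$, and $u\ge a(\pi-\eta\rho)$ in $Q_\rho(x_0,0)$. Then $\pi\ge(g(a\xi)-Ca\eta)\tau$ at some point of $K_{-\tau}\cap B$.*

*Proof.* (i) Let $V=g(a\xi)+C_1a\eta$ and suppose that $\pi>V\tau$ on $W_{-\tau}\cap B$. Put
$$\hat\pi=\pi+\eta|x-x_0|^2/\rho-V\min\{\tau,|t|\}.$$
Then $\hat\pi>0$ on $W_t\cap B$ for $t\le-\tau$, and $\hat\pi(x_0,0)=0$. Points of $W_t\cap B$ where $\hat\pi\le0$ lie in $B_{\rho/10}(x_0)$. Let $(x_1,t_1)$, with $t_1\in(-\tau,0]$, be a first such point.

Since the front does not jump, $\hat\pi(x_1,t_1)=0$, and $u=0$ on $\{\hat\pi\le0\}$ up to time $t_1$. Lemma 6(ii) gives $u\le a(1+C\eta)\hat\pi^+$ near $(x_1,t_1)$. Definition 3 then gives $V\le g(a\xi)+Ca\eta$, which is false for large $C_1$.

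(ii) Let $V=g(a\xi)-C_1a\eta>0$ and suppose that $\pi<V\tau$ on $K_{-\tau}\cap B$. With $\tau'=(1-\eta)\tau$, put
$$\hat\pi=\pi-\eta|x-x_0|^2/\rho-\frac{V}{1-\eta}\min\{\tau',|t|\}-\frac M\eta(|t|-\tau')^+ .$$
Then $\hat\pi<0$ on $K_t\cap B$ for $-\rho^2<t\le-\tau'$, and $\hat\pi(x_0,0)=0$. As before, there is a first contact between the ice and $\{\hat\pi\ge0\}$. It occurs in $B_{\rho/10}(x_0)\times(-\tau',0]$, at a point where $\hat\pi=0$. Lemma 6(iii) and Definition 3 give $V/(1-\eta)\ge g(a\xi)-Ca\eta$, which is false for large $C_1$. ∎

## 3. Existence of flat balls

### 3.1. Growth of the accumulated heat

Put
$$w(x,t)=\int_{-\infty}^tu(x,s)\,ds,\qquad d(x,t)=\operatorname{dist}(x,K_t).$$
Although $w$ satisfies no equation, it grows like a solution of the obstacle problem.

We use the following consequence of the Harnack inequality and Hopf's lemma. If $B_d(x)\subset\Omega_s$ with $d_0\le d\le2$, then
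$$u(y,t)\ge c(d_0)\,u(x,s+1)\,(d-|y-x|)\qquad\text{for } s+2\le t\le s+3. \tag{5}$$

**Lemma 8.** *(i) Let $d=d(x,t)$. If $B_{3d}(x)\subset D$ and $u\le1$ in this ball up to time $t$, then $w(x,t)\le Cd^2$.*

*(ii) If $x\in W_t$ and $B_r(x)\subset D$, then the average of $w(\cdot,t)$ over $B_r(x)$ is at least $cr^2$.*

*Proof.* (i) For $r=2^{-k}d$, $k\ge0$, let $J_r$ be the interval of times $s\le t$ with $r\le d(x,s)<2r$. It suffices to show that $\int_{J_r}u(x,s)\,ds\le Cr^2$ and to sum over $k$. Rescale so that $r=1$.

Suppose that $s,s+3\in J_1$, and put $a=u(x,s+1)\le1$. In $\{|y-x|\ge\frac12\}\times[s+2,s+3]$ consider
$$c_1a\big(e^{A(R(t')-|y-x|)}-1\big),\qquad R(t')=d(x,s)+c_2a(t'-s-2).$$
Choose $A$ large, then $c_1$ small, then $c_2$ small. This is a strict lower barrier for (2), and by (5) it lies below $u$ on the parabolic boundary. Hence
$$d(x,s+3)\ge d(x,s)+c_2\,u(x,s+1).$$
The integral of $d(x,s+3)-d(x,s)$ over these $s$ is at most $3$. The omitted part of $J_1$ has length at most $3$, and $u\le1$ there. This proves (i).

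(ii) Take $x=0$ and $r=2$. For $\eta>0$ let
$$m(s)=\eta+C\int_{-\infty}^se^{-c_0(s-s')}\int_{B_2}u(y,s')\,dy\,ds'.$$
Then $m'\ge-c_0m$, and $m(s)>\sup_{B_1}u(\cdot,s)$ by Theorem 4(a). Starting at a time $s_0$ at which $u\equiv0$, consider
$$2m(s)\big(1-e^{-A(|y|-R(s))}\big),\qquad R(s)=\tfrac12-C_1\int_{s_0}^sm .$$
Choose $A$ large, then $c_0$ small and $C_1$ large. As long as $R\ge\frac14$, this is a strict upper barrier in $B_1$ that exceeds $u$ on $\partial B_1$. Since $0\in W_t$, we must have $C_1\int_{s_0}^tm\ge\frac14$. Let $\eta\to0$. ∎

We record three consequences. In each, $u\le\delta\le1$ up to time $t$ in a fixed multiple of the balls involved. The third also uses Theorem 4(a).
$$x\in W_t\ \Longrightarrow\ \Omega_t\cap B_r(x)\text{ contains a ball of radius }cr; \tag{6}$$
$$x\in W_t,\ t'<t\ \Longrightarrow\ \operatorname{dist}(x,W_{t'})\le C\sqrt{\delta(t-t')}; \tag{7}$$
$$x\in K_t\ \Longrightarrow\ \int_{-\infty}^t\sup_{Q_r(x,s)}u\,ds\le Cr^2. \tag{8}$$

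The goal of this section is the following statement.

**Proposition 9.** *For every $\epsilon\in(0,1)$ there are $\delta,\rho_*>0$, depending only on $n,\Lambda,\epsilon$, with the following property. If $u$ solves (2) in $B_{10}$, $u\le\delta$ for $t\le0$, and $0\in\Gamma_0$, then $B_3$ contains a ball of radius at least $\rho_*$ that is $\epsilon$-flat at time $0$.*

### 3.2. Roughness accelerates the front

Let $u$ be as in the proposition. We will measure time by a parameter $s$ that records the heat supplied. For now, let $\tau(s)\le0$ be any nondecreasing, left-continuous step function, and put $\Omega^s=\Omega_{\tau(s)}$. Let $v(x,s)$ be defined for $x$ in a ball inside $B_3$, and assume that
$$v(\cdot,s)\text{ is positive and continuous with }\mathcal P^-(D^2v)\le0\text{ in }\Omega^s,\qquad v(\cdot,s)=0\text{ outside }\Omega^s. \tag{9}$$

Fix a universal $N$ such that $\mathcal P^-(D^2|x|^{-N})>0$ away from the origin, and put $C_0=10N+1$. Fix a universal $L\ge100$ with $(L/4-2)^{-N}\le e^{-C_0}/8$.

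Given $\kappa>0$, we say that there is a *test plane* at $(x_0,s_0)$, of size $\rho$, slope $a$ and speed $V$, if $x_0\notin\Omega^{s_0}$ and, for some unit vector $\nu$,
$$v(x,s)\ge a\big[(x-x_0)\cdot\nu+V(s-s_0)-\kappa\rho\big]\quad\text{in }B_{L\rho}(x_0)\times[s_0-\rho/V,s_0].$$
Thus the front at $x_0$ has barely kept ahead of a plane with speed $V$.

**Lemma 10.** *There are $\kappa,\vartheta\in(0,\frac1{100})$, depending only on $n,\Lambda,\epsilon$, with the following property. Suppose that there is a test plane with parameters $(\rho,a,V)$, and that no ball of radius $\rho/10$ in $B_3$ is $\epsilon$-flat at time $0$. Then, inside its cylinder, there is a test plane with parameters $(\vartheta\rho,a',V')$, where*
$$\frac a2\le a'\le2a,\qquad \frac{V'}{a'}=\frac1{1+\kappa}\,\frac Va .$$

*Proof.* Normalize $x_0=0$, $\nu=e_n$, $\rho=1$, $a=1$, and use $\sigma=V(s-s_0)/(1+\kappa)$ in place of $s$. Then
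$$v\ge z:=x_n+\sigma-2\kappa\qquad\text{in }B_L\times[-\tfrac34,0].$$
In particular, $B_L\cap\{z>0\}\subset\Omega^\sigma$.

*Step 1: a pocket increases the slope.* The ball $B=B_{1/10}(e_n/2)$ is water when $\sigma=0$, and it is not $\epsilon$-flat. So there are a time $t$ and points $X\in K_t\cap B$, $Y\in W_t\cap B$ with $X_n-Y_n>\epsilon/10$.

Define $\sigma_1$ by $z(X,\sigma_1)=\epsilon/100$. Then $X\in\Omega^{\sigma_1}$. Hence $\Omega^{\sigma_1}\supset\Omega_t$, and $Y\in\overline{\Omega^{\sigma_1}}$. By (6), there is a ball $B_r(Y^*)\subset\Omega^{\sigma_1}\cap B_{\epsilon/100}(Y)$ with $r=c\epsilon$. The plane $\{z=0\}$ reaches $Y^*$ later, at some $\sigma_2\in(\sigma_1,-\frac14)$.

For $\sigma\ge\sigma_2$ we have $v\ge r/4$ on $B_{r/4}(Y^*+re_n/2)$. The weak Harnack inequality in $B_r(Y^*)$ gives $v\ge c_1r$ on $B_{r/2}(Y^*)$. Therefore, for $\sigma_2\le\sigma\le\sigma_2+c_1r/4$,
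$$v-z\ge c_1r/4\quad\text{on }B_{c_1r/8}(Y^*+c_1re_n/4)\subset\{z\ge c_1r/8\}.$$
Apply the weak Harnack inequality and Hopf's lemma to $v-z\ge0$ in $B_L\cap\{z>0\}$. We obtain a small $b=b(n,\Lambda,\epsilon)>0$, independent of $\kappa$, such that
$$v\ge(1+b)z\qquad\text{in }\overline B_{L/2}\times[\sigma_2,\sigma_2+b]. \tag{10}$$

*Step 2: a barrier carries the gain to the origin.* Let $\beta(\sigma)\not\equiv0$ be a translate of a fixed smooth function, supported in $(\sigma_2,\sigma_2+b)$, with $0\le\beta\le b$ and $|\beta'|\le1$. Define
$$k'+C_0k=2^{-N}\beta,\quad k(\sigma_2)=0,\qquad \bar k=2^{-N}\!\int\beta,\qquad \kappa=\tfrac14e^{-C_0}\bar k .$$
Then $0\le k\le\bar k$ and $k(0)\ge4\kappa$. On $U_\sigma=B_{L/2}\cap\{z>-\frac12\}$, for $\sigma_2\le\sigma\le0$, put
$$\varphi=(1+\beta)z+kE-\kappa,\qquad E=\big(|x'|^2+(z+1)^2\big)^{-N/2}.$$
Here $E\le2^N$ and $|\nabla E|\le2NE$. Also $\mathcal P^-(D^2\varphi)\ge0$, and $\frac12\le|\nabla\varphi|\le2$ because $b$ is small. For $|x|\ge L/4$ we have $kE\le\kappa/2$. By (10), $\varphi\le v$ on $\partial U_\sigma$.

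Consider the compact set of $(x,\sigma)$ with $x\in\overline U_\sigma\setminus\Omega^\sigma$ and $\varphi\ge0$. It contains $(0,0)$, since $\varphi(0,0)\ge\kappa$. At each of its points $z\le0$, and so
$$kE\ge\kappa,\qquad |z|\le kE\le b^2,\qquad |x|<L/4,\qquad \sigma\ge\sigma_2+\kappa .$$
Let $(x^*,\sigma^*)$ be a point of this set with least $\sigma$. Because $\Omega^\sigma$ increases, $\varphi(x^*,\sigma^*)=0$, and $U_\sigma\cap\{\varphi>0\}\subset\Omega^\sigma$ for $\sigma\le\sigma^*$. The maximum principle gives $v\ge\varphi$ in $U_\sigma$ for $\sigma_2\le\sigma\le\sigma^*$.

At $(x^*,\sigma^*)$ we have
$$\varphi_\sigma\le1+\beta+\big(k'+(2N+1)k\big)E,\qquad |\nabla\varphi|^2\ge1+2\beta-8NkE .$$
Hence $|\nabla\varphi|^2-\varphi_\sigma\ge\beta-(k'+C_0k)E\ge0$. Write $\nabla\varphi(x^*,\sigma^*)=q\nu^*$ with $|\nu^*|=1$. For $\sigma\le\sigma^*$, near $(x^*,\sigma^*)$, Taylor's formula gives
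$$v\ge q\big[(x-x^*)\cdot\nu^*+q(\sigma-\sigma^*)\big]-C(\epsilon)\big(|x-x^*|^2+|\sigma-\sigma^*|^2\big).$$
For small $\vartheta=\vartheta(n,\Lambda,\epsilon)$, this is a test plane of size $\vartheta$. In the original variables its slope is $qa$ and its speed is $qV/(1+\kappa)$. ∎

### 3.3. Proof of Proposition 9

*Step 1: the clock.* By Lemma 8(ii), there is $x_1\in B_1$ with $w(x_1,0)\ge c_0$. Choose $\bar t$ with $w(x_1,\bar t)=c_0/2$. By Lemma 8(i), $d(t):=d(x_1,t)$ lies in $[r_0,1]$ for $\bar t\le t\le0$, with $r_0$ universal.

For $\tau_0\in[\bar t,\bar t+3)$ put $\tau_j=\tau_0+3j$ and $a_j=u(x_1,\tau_j+1)\in(0,\delta]$, for those $j\ge0$ with $\tau_j+3\le0$. The mean of $\sum a_j$ over $\tau_0$ is at least $c_0/6-\delta$. So we can fix $\tau_0$ with $\sum a_j\ge c_0/7$. Put
$$s_{-1}=0,\qquad s_j=a_0+\dots+a_j,\qquad \tau(s)=\tau_j\ \text{ for } s\in(s_{j-1},s_j].$$
By (5), there is a universal $c_*\in(0,1)$ such that
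$$u(x,t)\ge c_*a_j\big(d(\tau_j)-|x-x_1|\big)\qquad\text{for }t\in I_j:=[\tau_j+2,\tau_j+3]. \tag{11}$$

Let $V_0=7/c_0$, and let $s_*$ be the least $s>0$ with $d(\tau(s))\le r_0/2+V_0s$. It exists, and $s_*\ge r_0/(2V_0)$. Let $x_*$ be a point of $K_{\tau(s_*)}$ nearest to $x_1$, and let $\nu$ be the unit vector from $x_*$ towards $x_1$. For $0<s\le s_*$,
$$d(\tau(s))-|x-x_1|\ge(x-x_*)\cdot\nu+V_0(s-s_*)-C|x-x_*|^2. \tag{12}$$

*Step 2: the function $v$.* Let $\rho_0$ be small. On $B_{L\rho_0}(x_*)$ put
$$\zeta=2-\frac{|x-x_*|^2}{(L\rho_0)^2},\qquad \lambda=\frac{n}{\Lambda L^2\rho_0^2},$$
so that $1\le\zeta\le2$ and $\lambda\zeta+\mathcal P^+(D^2\zeta)\le0$. For $s\in(s_{j-1},s_j]$ and $x\in\Omega^s$, define
$$v(x,s)=\min\Big\{1,\ \min_{t\in I_j}\Big[\frac{u(x,t)}{a_j}+e^{-\lambda(t-\tau_j-2)}\zeta(x)\Big]\Big\},$$
and put $v=0$ outside $\Omega^s$.

The bracket is a parabolic supersolution in $\Omega^s\times I_j$. Where $v<1$, the inner minimum is not attained at the initial time of $I_j$. A function of $x$ touching $v$ from below at such a point therefore touches the bracket from below in a backward cylinder. This proves (9).

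By (11) and (12), if $\rho_0$ is small in terms of $\kappa$, there is a test plane at $(x_*,s_*)$ with parameters $(\rho_0,c_*,V_0)$.

*Step 3: a lower bound on $V/a$.* Consider a test plane at $(x_0,s_0)$, with normal $\nu_0$, whose parameters satisfy
$$4e^{-\lambda/2}\le a\rho,\qquad 4\delta\le\rho/V. \tag{13}$$
At $x^\sharp=x_0+3\rho\nu_0$ we have $v\ge a\rho$ for $s\in[s_0-\rho/V,s_0]$.

The intervals $(s_{j-1},s_j]$ contained in $[s_0-\rho/V,s_0)$ have total length at least $\rho/(2V)$. For each of them, $I_j$ ends no later than $\tau(s_0)$, and $u(x^\sharp,t)\ge a_ja\rho/2$ on the second half of $I_j$. Thus
$$w(x^\sharp,\tau(s_0))\ge\frac{a\rho^2}{8V}.$$
Since $x_0\in K_{\tau(s_0)}$, Lemma 8(i) bounds the left side by $C\rho^2$. Hence $V/a\ge c_1$, with $c_1$ universal.

*Step 4: conclusion.* Fix an integer $k$ with $(1+\kappa)^{-k}V_0/c_*<c_1$. Choose $\rho_0$, and then $\delta$, so small that (13) holds whenever
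$$\rho=\vartheta^k\rho_0,\qquad a\ge2^{-k}c_*,\qquad V\le2^kV_0 .$$
This is possible because $e^{-\lambda/2}$ tends to zero faster than $\rho_0$. If there were no $\epsilon$-flat ball of radius at least $\rho_*=\vartheta^k\rho_0/10$, we could apply Lemma 10 $k$ times. The last test plane would contradict Step 3. ∎

## 4. Improvement of flatness

We say that $(x,t)\in\Gamma$ is *$\beta$-flat at scale $r$, in the direction $\nu$,* if
$$(y-x)\cdot\nu\le\beta r\ \text{ on }K_t\cap B_r(x),\qquad (y-x)\cdot\nu\ge-\beta r\ \text{ on }W_t\cap B_r(x).$$

**Proposition 11.** *There are universal $N_1>0$ and $\varsigma,\epsilon_1\in(0,1)$ with the following property. Let $\epsilon\le\epsilon_1$, $(x_0,t_0)\in\Gamma$ and $\mathcal B=B_{r\epsilon^{-N_1}}(x_0)\subset D$. Suppose that $u\le\epsilon^{N_1}$ in $\mathcal B$ up to time $t_0$ and that, for a unit vector $\nu$,*
$$(X-Y)\cdot\nu\le\epsilon(r+|X-Y|)\qquad\text{for }X\in K_t\cap\mathcal B,\ Y\in W_t\cap\mathcal B,\ t\le t_0 .$$
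*Then $(x_0,t_0)$ is $\epsilon^{1+\varsigma}$-flat at scale $r$.*

Put $\theta=\epsilon^{\gamma_0/100}$ and $R=\epsilon^{-N_0}$, where $N_0\ge5$ is fixed in Lemma 12. Take $N_1=2N_0+10$. Normalize $(x_0,t_0)=(0,0)$, $\nu=e_n$ and $r=\theta/10$. Then in $B_{20R}$, for $t\le0$,
$$u\le\delta:=\epsilon^{10}R^{-2},\qquad X_n-Y_n\le2\epsilon(\theta+|X'-Y'|)\quad\text{for }X\in K_t,\ Y\in W_t. \tag{14}$$

Let $t_-<0$ be the first time at which $e_n\in W_t$. For $t\in[t_-,0]$, choose $s(t)\in[0,1]$ with $s(t)e_n\in\Gamma_t$. Define the continuous positive functions
$$m(t)=\sup_{Q_{10}(0,t)}u,\qquad b(t)=R^{-3}\sup_{Q_{2R}(0,t)}u .$$
By (14), $B_{1/2}\subset K_{t_-}$. Lemma 8(ii) and (8) therefore give
$$\int_{t_-}^0m\ge c,\qquad \int_{t_-}^0b\le\frac CR. \tag{15}$$

### 4.1. The temperature near a flat front

The temperature is not assumed to be nondegenerate. The next lemma shows that it is nevertheless almost linear, except at times that contribute very little heat.

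**Lemma 12.** *If $t\in[t_-,0]$ and $m(t)>b(t)$, there is a number $a$, comparable to $m(t)$, such that*
$$|u-a(x_n-s(t))^+|\le Ca\epsilon\qquad\text{in }Q_{10}(0,t).$$

*Proof.* Translate $(s(t)e_n,t)$ to the origin and put $M(r)=\sup_{Q_r}u$. By (14) and (7), for $1\le r\le R$,
$$u=0\ \text{ in }Q_r\cap\{x_n\le-5\epsilon r\},\qquad u>0\ \text{ in }Q_r\cap\{x_n\ge5\epsilon r\}. \tag{16}$$

If $M(r/2)\le2^{-6}M(r)$ for all $r=2^{-j}R\ge R^{1/2}$, then $m(t)\le R^{-3}M(R)\le b(t)$. So $M(r_0/2)>2^{-6}M(r_0)$ for some $r_0\in[R^{1/2},R]$. Put $E_0=M(r_0)/r_0$.

By Lemma 6(i), the maximum of $u$ over $\overline Q_{r_0/2}$ is attained at height at least $cr_0$. By interior Hölder continuity, $u\ge2^{-7}M(r_0)$ at the same place a time $cr_0^2$ earlier. The Harnack inequality and Hopf's lemma give
$$u(\rho e_n,0)\ge cE_0(\rho-5\epsilon r_0)\qquad\text{for }0<\rho\le cr_0. \tag{17}$$

Let $r_k=\vartheta^kr_0$, where $\vartheta$ is small and universal, and let $a_0=0$. As long as $r_k\ge11$, we construct numbers such that $|u-a_kx_n^+|\le E_kr_k$ in $Q_{r_k}$ and
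$$|a_{k+1}-a_k|\le CE_k,\qquad E_{k+1}=\tfrac12E_k+C_2\epsilon|a_k|. \tag{18}$$
For the inductive step, rescale so that $r_k=1$. By (16) and Lemma 6(i),
$$|u-a_kx_n^+|\le\mu:=C\epsilon(|a_k|+E_k)\qquad\text{in }Q_{1/2}\cap\{x_n\le5\epsilon\}.$$
Apply Lemma 5 to $u-a_kx_n\mp\mu$ above $\{x_n=5\epsilon\}$. It gives $a_{k+1}$ with $|u-a_{k+1}x_n^+|\le CE_k\vartheta^{1+\gamma_0}+C\mu$ in $Q_\vartheta$. This proves (18) for small $\vartheta$ and $\epsilon$.

From (18),
$$E_{k+1}-4C_2\epsilon|a_{k+1}|\le\tfrac34\big(E_k-4C_2\epsilon|a_k|\big),$$
so that
$$E_k\le4C_2\epsilon|a_k|+(3/4)^kE_0. \tag{19}$$
For a large universal $k_0$, (17) and (19) give $a_{k_0}\ge cE_0$, with $c$ independent of $k_0$. By induction, (18) and (19) then yield, for $k\ge k_0$,
$$a_k\ge(9/10)^{k-k_0}cE_0,\qquad E_k/a_k\le4C_2\epsilon+C(3/4)^{k_0}(5/6)^{k-k_0}.$$
The last admissible $k$ is at least $c\log R$. For a large universal $N_0$, it therefore satisfies $E_k\le C\epsilon a_k$. Take $a=a_k$. ∎

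### 4.2. A four-point inequality

Let $\mathcal Z=\{|x'|\le2,\ |x_n|\le2\}$ and $A=\epsilon\theta^{-6}$. For $\alpha\in(0,\frac12)$ and $z\in\mathbb R^{n-1}$ with $|z|\le\theta$, define
$$\Psi(\xi,\tilde\xi)=\frac1\alpha\big(\theta^2+|\xi-\tilde\xi|^2\big)^{\alpha/2}+C_1(|\xi|^2+|\tilde\xi|^2),\qquad \chi(t)=C_1\epsilon\theta\int_t^0m+\frac1\epsilon\int_{t_-}^tb,$$
$$\begin{aligned}\Phi={}&(X-Y)_n+(\tilde X-\tilde Y)_n-A|X'-Y'-z|^2-A|\tilde X'-\tilde Y'+z|^2\\&-\epsilon\theta\,\Psi(Y',\tilde Y')-\chi(t).\end{aligned}$$
Fix a universal $C_1\ge10^3$ so large that $\chi>10\epsilon\theta$ on $[t_-,t_-+1]$. This is possible by (15). Note that $\chi(0)\le\epsilon^3$ and $|\chi'|\le\epsilon^8$.

**Lemma 13.** *There is a universal $\alpha$ such that, for small $\epsilon$, we have $\Phi<0$ whenever $t\in[t_-,0]$, $X,\tilde X\in K_t\cap\mathcal Z$ and $Y,\tilde Y\in W_t\cap\mathcal Z$.*

*Proof.* The constants $C,c$ below do not depend on $\alpha$. We take $\alpha$ small, and then $\epsilon$ small depending on $\alpha$.

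*Step 1: the first contact.* Suppose the claim fails. Let $t_1$ be the first time at which $\max\Phi\ge0$, and let $X,Y,\tilde X,\tilde Y$ maximize $\Phi$ at time $t_1$. Put
$$Z=X-Y,\quad \tilde Z=\tilde X-\tilde Y,\quad s=s(t_1),\quad \ell=(\theta^2+|Y'-\tilde Y'|^2)^{1/2},\quad H=\epsilon\theta\ell^\alpha .$$
By (14), $Z_n-\frac A2|Z'-z|^2\le5\epsilon\theta$, and likewise for $\tilde Z$. So $\Phi\ge0$ implies
$$\begin{gathered}t_1>t_-+1,\qquad |Y'|,|\tilde Y'|\le\tfrac1{10},\qquad \ell\le(10\alpha)^{1/\alpha}\le\tfrac1{100},\\ |Z'-z|,\ |\tilde Z'+z|\le\theta^3,\qquad |Z_n|,|\tilde Z_n|\le C\epsilon\theta,\qquad Z_n+\tilde Z_n\ge H/\alpha .\end{gathered}\tag{20}$$
By (14), all four points have height $s+O(\epsilon)$.

The two pairs are exchanged by $z\mapsto-z$, so every construction for $(X,Y)$ has a counterpart for $(\tilde X,\tilde Y)$. Put
$$\psi(\xi)=\epsilon\theta\big[\Psi(\xi,\tilde Y')-\Psi(Y',\tilde Y')\big],\qquad p=\nabla\psi(Y'),\qquad p_X=2A(Z'-z),\qquad p_Y=p_X-p .$$
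Then $|\nabla\psi|\le C\epsilon$, $|p|\le CH/\ell$ and $|p_X|,|p_Y|\le CA\theta^3$. Define
$$l_X=x_n-X_n-p_X\cdot(x'-X'),\qquad \pi_X=l_X-CA|x-X|^2,$$
$$l_Y=x_n-Y_n-p_Y\cdot(x'-Y'),\qquad \pi_Y=l_Y+CA|x-Y|^2 .$$
The Hessian of $\Phi$ in the space variables is bounded by $CA$. Hence, for $t_-\le t\le t_1$ and points $X^*,\tilde X^*\in K_t\cap\mathcal Z$, $Y^*,\tilde Y^*\in W_t\cap\mathcal Z$,
$$\pi_X(X^*)+\pi_{\tilde X}(\tilde X^*)\le\pi_Y(Y^*)+\pi_{\tilde Y}(\tilde Y^*)+\chi(t)-\chi(t_1). \tag{21}$$
In particular, $\pi_Y\ge0$ on $W_{t_1}\cap\mathcal Z$.

Apply Lemma 7(i) with $\rho=\frac12$, a small universal $\eta$, and slope $Cm(t_1)$. For $0<\tau\le\frac18$, it gives a point of $W_{t_1-\tau}$ where $\pi_Y\le Cm(t_1)\tau$, and likewise for $\tilde Y$. Insert these points and $\tilde X^*=\tilde X$ in (21). We obtain
$$\pi_X\le\epsilon^7\tau\quad\text{on }K_{t_1-\tau}\cap\mathcal Z,\qquad 0\le\tau\le\tfrac18. \tag{22}$$
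Taking also $X^*=X$ and letting $\tau\to0$, we obtain $\chi'(t_1)\le Cm(t_1)$. Thus $b(t_1)\le C\epsilon\,m(t_1)$, and Lemma 12 applies at time $t_1$. With its slope $a$, put $U=u/a$. Then
$$|U-(x_n-s)^+|\le C\epsilon\qquad\text{in }Q_{10}(0,t_1). \tag{23}$$
In its positivity set, $U$ solves an equation with the same ellipticity as $F$.

*Step 2: the difference of two translates.* Put $y=x_n-s-C_3\epsilon$. By (16), we can choose $C_3$ so that the four points, and the ice in $\mathcal Z\times[t_1-1,t_1]$, lie in $\{y<-C_3\epsilon/2\}$. Define
$$q(x,t)=U(x,t)-U(x+Z,t),\qquad \zeta=x'-Y',\qquad \mathcal E=A\epsilon^{1/2}.$$
In $\{y>0\}$, $q$ is both a subsolution and a supersolution. We claim that
$$q\le\psi(x')+C\mathcal E\quad\text{and}\quad q\le C\epsilon\theta\qquad\text{on }\{y=0,\ |x'|\le\tfrac34\}\times[t_1-\tfrac12,t_1]. \tag{24}$$

Fix $x'$. Let $Y^*$ be a lowest point of $W_{t_1}\cap\mathcal Z$ over the closed disc of radius $\epsilon^{1/2}$ about $x'$. Let $X^*$ be a highest point of $K_{t_1-1}\cap\mathcal Z$ over the closed disc of the same radius about $x'+Z'$. Both have height $s+O(\epsilon)$.

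Use (23) and Lemma 6(ii), (iii) at scale $\epsilon^{1/2}$, with $\pi=x_n-Y_n^*$ and $\pi=x_n-X_n^*$ respectively. On $\{y=0\}$ they give
$$q\le X_n^*-Y_n^*-Z_n+C\epsilon^{3/2}.$$
By (7), $Y^*$ and $\tilde Y$ are within $C\epsilon^5$ of $W_{t_1-1}$. At time $t_1-1$ we have $\Phi<0$. Comparing this with the value at the contact, we get
$$X_n^*-Y_n^*-Z_n\le A|X^{*\prime}-Y^{*\prime}-z|^2-A|Z'-z|^2+\psi(Y^{*\prime})+\epsilon^3 .$$
Since $|X^{*\prime}-Y^{*\prime}-Z'|\le2\epsilon^{1/2}$, the first bound in (24) follows. The second follows in the same way from (14) at time $t_1-1$.

From now on, $Q_r^+$ denotes the part $\{y>0\}$ of the cylinder of radius $r$ at $(O,t_1)$, where $O=(Y',s+C_3\epsilon)$. By (23) and the interior gradient estimate,
$$|\nabla U-e_n|\le\frac{C\epsilon}{x_n-s}\qquad\text{for }y\ge-C_3\epsilon/4 . \tag{25}$$
Hence $q\le C\epsilon\theta/y$. By (24), the function $(q-C\epsilon\theta)^+$, extended by zero to $\{y\le0\}$, is a subsolution. Its $L^{1/2}$ norm is at most $C\epsilon\theta$. Theorem 4(a) gives
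$$q\le C\epsilon\theta\quad\text{in }Q^+_{1/4}. \tag{26}$$

*Step 3: a gain for one of the two pairs.* Since $(1+x)^\alpha-1\le2\alpha x^{1/2}$, we have $\psi\le CH(|\zeta|/\ell)^{1/2}$. Also $C\mathcal E\le H$. Let $S(r)=\sup_{Q_r^+}q^+$. For $\ell\le r\le\frac14$ and $\vartheta\le\frac12$, Lemma 6(i) and (24) give
$$S(\vartheta r)\le C\vartheta S(r)+CH(r/\ell)^{1/2}.$$
Iterating from (26), with a small universal $\vartheta$, we find $q\le CH$ in $Q^+_{8\ell}$.

Moreover, $\psi\le p\cdot\zeta+CH|\zeta|^2/\ell^2$ for $|\zeta|\le8\ell$. So $\hat q=q-p\cdot\zeta-C\mathcal E$ satisfies
$$\hat q\le CH\ \text{ in }Q^+_{8\ell},\qquad \hat q\le CH|\zeta|^2/\ell^2\ \text{ on }\{y=0\}. \tag{27}$$

At $x=O+\ell e_n$ and $t=t_1-\ell^2$, (20) and (25) give
$$q(x,t)+\tilde q(x+Z,t)=U(x,t)-U(x+Z+\tilde Z,t)\le-\frac H\alpha+C\epsilon\theta^2\le-\frac{2H}{3\alpha}.$$
One of the two terms on the left is at most $-H/(3\alpha)$. In either case, the point concerned lies in the half cylinder of radius $4\ell$ of its pair, at height $\ell+O(\epsilon)$. For that pair, the Harnack inequality and Hopf's lemma applied to $CH-\hat q\ge0$ give
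$$\hat q+\frac{cH}{\alpha\ell}\,y\le CH\qquad\text{in }Q^+_{\ell/2}.$$

Now subtract $CH|\zeta|^2/\ell^2$ and apply Lemma 6(i), using (27). Since $H/\ell^2\le A$, both pairs satisfy
$$q\le p\cdot\zeta+By+CA|\zeta|^2+C\mathcal E\qquad\text{in }Q^+_{\ell/4}, \tag{28}$$
where
$$B=CH/\ell\ \text{ for one pair},\qquad B=(C-c/\alpha)H/\ell\ \text{ for the other}. \tag{29}$$
In both cases $|B|\le A\theta^3$.

*Step 4: comparison of the slopes.* Apply Lemma 6(ii), (iii) at scale $\theta^3$, using (22) and (23). In the cylinders of radius $\theta^3/2$ at $(Y,t_1)$ and $(X,t_1)$ respectively,
$$U\le(1+CA\theta^3)\pi_Y^+,\qquad U\ge(1-CA\theta^3)(\pi_X-\epsilon^3)^+. \tag{30}$$

Put $r=\epsilon^{1/4}$, so that $Ar^2=\mathcal E$. In $Q_r^+$ consider
$$v_1=U-l_Y-C\mathcal E,\qquad v_2=(U-l_X)(\cdot+Z)+By+C\mathcal E .$$
These solve the same equation. Since $l_X(\cdot+Z)=l_Y-p\cdot\zeta$, inequality (28) says that $v_1\le v_2$. By (30), $v_1\le CA\theta^3y$ and $v_2\ge-CA\theta^3y$.

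Put $\mu=\epsilon^{3/8}$ and $\eta=A\epsilon^{\gamma_0/8}=\epsilon\theta^{13/2}$. Lemma 5 gives $|\beta|\le CA\theta^3$ with
$$v_1\le\beta y+C\eta\mu,\qquad v_2\ge\beta y-C\eta\mu\qquad\text{in }Q_{2\mu}^+ .$$
The quantities $\mathcal E$, $A\mu^2$ and $A\theta^3\epsilon$ are all at most $\eta\mu$. Using (30) in the layer $\{y\le0\}$ and its translate by $Z$, we conclude that
$$\begin{aligned}U&\le(1+\beta)(\pi_Y+C\eta\mu)^+&&\text{in }Q_\mu(Y,t_1),\\ U&\ge(1+\beta-B)(\pi_X-C\eta\mu)&&\text{in }Q_\mu(X,t_1).\end{aligned}\tag{31}$$

*Step 5: the contradiction.* Put
$$V_Y=g\big(a(1+\beta)\nabla l_Y\big),\qquad V_X=g\big(a(1+\beta-B)\nabla l_X\big).$$
By (22) and (31), Lemma 7 applies at the four points with $\rho=\mu$, $M=\epsilon^7$, and $C\eta$ in place of $\eta$. Insert the resulting points in (21) with $t=t_1-\tau$, divide by $\tau$, and let $\tau\to0$. We obtain
$$V_X+V_{\tilde X}\le V_Y+V_{\tilde Y}+Ca\eta-\chi'(t_1)\le V_Y+V_{\tilde Y}+Ca\epsilon\theta .$$
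On the other hand, (3) gives
$$V_Y-V_X\le Ca|p|+2\Lambda aB^+-\Lambda^{-1}aB^-,$$
and likewise for the second pair. Since $|p|$, $|\tilde p|$ and $\epsilon\theta$ are at most $CH/\ell$, (29) yields
$$0\le a\,(C-c/\alpha)\,H/\ell .$$
This is false for a small universal $\alpha$. ∎

*Proof of Proposition 11.* Let $h(\xi)$ be the greatest height of $K_0\cap\mathcal Z$ over $\xi$. Let $h_-(\xi)\le h(\xi)$ be the least height of $W_0\cap\mathcal Z$ over $\xi$. Lemma 13 at $t=0$ gives
$$h(\xi+z)-h_-(\xi)+h(\tilde\xi-z)-h_-(\tilde\xi)\le C\epsilon\theta^{1+\alpha}\qquad\text{for }|\xi|,|\tilde\xi|,|z|\le\theta .$$
Taking $z=0$ and $\xi=\tilde\xi$, we get $h-h_-\le C\epsilon\theta^{1+\alpha}$. For each $|z|\le\theta/2$, we also see that $h(\cdot+z)-h$ has oscillation at most $C\epsilon\theta^{1+\alpha}$ in $\{|\xi|\le\theta/2\}$.

Let $\phi$ be a standard mollifier supported in $\{|z|\le\theta/2\}$, and put $\bar h=h*\phi$. Then
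$$(\bar h-h)(\xi)=\int\big(h(\xi-z)-h(\xi)\big)\phi(z)\,dz,\qquad \nabla\bar h(\xi)=\int\big(h(\xi-z)-h(\xi)\big)\nabla\phi(z)\,dz .$$
These have oscillation at most $C\epsilon\theta^{1+\alpha}$ and $C\epsilon\theta^\alpha$ respectively. So $h$ and $h_-$ are within $C\epsilon\theta^{1+\alpha}$ of a single affine function. Since $h_-(0)\le0\le h(0)$, the origin is $C\epsilon\theta^\alpha$-flat at scale $\theta/10$. Take $\varsigma=\alpha\gamma_0/200$. ∎

## 5. Completion of the proofs of Theorems 1 and 2

*Proof of Theorem 2.* Normalize the ball to be $B_1$, and its direction to be $e_n$. Every point of $\Gamma$ over $B_1$ has $t<t_1$. We claim that, for suitable universal $\gamma_1$, $r_0$ and $\epsilon_0$, and for all $r\le r_0$,
$$\text{every }(x,t)\in\Gamma\text{ with }|x|\le\tfrac12+r^{1/4}\text{ is }r^{\gamma_1}\text{-flat at scale }r. \tag{32}$$

If $\epsilon_0\le r_0^4$, the hypothesis gives (32) for $r_0^2\le r\le r_0$. Let $r<r_0^2$, assume (32) at all scales in $[2r,r_0]$, and fix $(x,t)$ as in (32). The inductive hypothesis applies to all free boundary points over $B_{\sqrt r}(x)$, because $r^{1/4}+r^{1/2}\le(2r)^{1/4}$.

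At each scale $\rho\in[2r,r_0]$, a fixed portion of $B_{3\rho/4}(x)$ is ice at all times up to $t$. By the weak Harnack inequality, the supremum of $u$ drops by a fixed factor from one dyadic scale to the next. So there is a universal $c_0\in(0,1)$, independent of $\gamma_1$, such that
$$u\le\rho^{c_0}\qquad\text{in }B_\rho(x)\times(-\infty,t],\quad 2r\le\rho\le r_0. \tag{33}$$

Choose $\gamma_1$ with $(N_1+2)\gamma_1\le\frac14\min\{c_0,\varsigma\}$. Put
$$\epsilon=r^{\gamma_1/(1+\varsigma)},\qquad \bar r=r\epsilon^{-N_1-2},\qquad \mathcal B=B_{\epsilon^2\bar r}(x).$$
Then $\bar r\le r^{1-\varsigma/4}$. Hence $\bar r^{\gamma_1}/\epsilon\to0$ as $r\to0$, and (33) gives $u\le\epsilon^{N_1}$ in $\mathcal B$ up to time $t$.

Let $\nu$ be a direction of flatness of $(x,t)$ at scale $\bar r$. Consider $(y,t')\in\Gamma$ with $y\in\mathcal B$ and $t'\le t$. Since $K_t\subset K_{t'}$, its direction at scale $\bar r$ is within $C(\bar r^{\gamma_1}+\epsilon^2)$ of $\nu$. Summing a geometric series, the same holds at every scale in $[2r,\bar r]$.

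Let $X\in K_{t'}\cap\mathcal B$ and $Y\in W_{t'}\cap\mathcal B$. The segment $XY$ contains a point of $\Gamma_{t'}$. Its flatness at scale $\rho=2(r+|X-Y|)$ gives
$$(X-Y)\cdot\nu\le2\rho^{1+\gamma_1}+C(\bar r^{\gamma_1}+\epsilon^2)|X-Y|\le\epsilon(r+|X-Y|),$$
provided $r_0$ is small. Proposition 11 now shows that $(x,t)$ is $\epsilon^{1+\varsigma}$-flat at scale $r$. Since $\epsilon^{1+\varsigma}=r^{\gamma_1}$, this proves (32).

By (32), the slices $\Gamma_t\cap B_{1/2}$ are uniformly $C^{1,\gamma_1}$ hypersurfaces separating water from ice, with normals close to $e_n$. Together with (7), this shows that near any point of $\Gamma$ over $B_{1/2}$,
$$\{u>0\}=\{x_n>h(x',t)\},$$
where $h$ is $C^{1,\gamma_1}$ in $x'$ and nonincreasing in $t$.

If $h(x',t)-h(x',t')=\rho>0$, then Lemma 8(ii) and (33) give $\rho^2\le C\rho^{c_0}(t'-t)$. So $h$ is Hölder continuous in $t$, with exponent $1/(2-c_0)>\frac12$. By Theorem 4(d), $\nabla u$ is Hölder continuous up to $\Gamma$ and does not vanish there.

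Suppose that a smooth $\phi(x',t)$ touches $h$ from below or above. Then $u$ lies, respectively, below or above $(\partial_nu\pm\eta)(x_n-\phi)^+$ near the contact point, for every small $\eta>0$. Here $\partial_nu$ is evaluated at that point. Definition 3 therefore gives
$$h_t=-g(\nabla u)\sqrt{1+|\nabla_{x'}h|^2}$$
in the viscosity sense. The right side is Hölder continuous and negative, so the identity holds classically. Thus $h$ is $C^{1,\gamma}$ in $(x',t)$ for a universal $\gamma$. The implicit function theorem gives the function $T$, and the point is regular. ∎

*Proof of Theorem 1.* The set $S_t$ is relatively closed, because $\Sigma$ is closed and its points have nonnegative times.

Let $\delta$ and $\rho_*$ be given by Proposition 9 for $\epsilon=\epsilon_0$. Let $x\in S_t\cap D'$, and choose $t_0\le t$ with $(x,t_0)\in\Sigma$. Then $u(x,s)=0$ for all $s\le t_0$. By uniform continuity, there is $r_1=r_1(u,t,D')>0$ such that
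$$u\le\min\{\delta,\epsilon_0\}\qquad\text{in }B_{10r_1}(x)\times(-\infty,t_0].$$
For every $r\le r_1$, Proposition 9 gives an $\epsilon_0$-flat ball of radius at least $\rho_*r$ inside $B_{3r}(x)$. By Theorem 2, the concentric ball of half the radius contains no point of $S_t$.

Consequently there is a universal integer $k$ such that every sufficiently small dyadic cube has a subcube, $k$ generations down, that misses $S_t\cap D'$. The number of dyadic cubes meeting this set is therefore multiplied by at most $2^{nk}-1$ every $k$ generations. This proves the covering bound with
$$\varepsilon_*=n-k^{-1}\log_2(2^{nk}-1)>0 .$$
The bound on the Hausdorff dimension follows by taking a countable union over $t$ and $D'$.

Finally, $|S_t|=0$. On the open set $\Omega_t\setminus S_t$, the melting time $T$ is $C^{1,\gamma}$ and satisfies $|\nabla T|=1/g(\nabla u)$. The coarea formula gives (4). ∎
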